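\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Polynomial interpolation at random nodes in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
With the complex Monge--Amp\`ere equation in place of the logarithmic potential,
we extend the Runge--Walsh theory of polynomial interpolation to independent
random nodes in any dimension, without oversampling. We find the exponential
size of the nodal basis functions, the growth rate of the Lebesgue constant, and
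the exact region of convergence. On a real set, the interpolants converge in
probability for every analytic function if and only if the nodes are drawn from
the equilibrium measure.
\end{abstract}

\section{Introduction}

In one variable, the success of polynomial interpolation of high degree $r$ is
decided by the distribution of the nodes. If they are distributed according to a
measure with logarithmic potential $U$, then the node polynomial has size
$e^{rU}$, and the interpolants converge inside a level curve of $U$. This
explains both Runge's example and the merit of Chebyshev points \cite{Walsh}.
In $n\ge2$ variables the space $\cP_r$ of polynomials of total degree at most $r$
needs $N_r=\binom{r+n}{n}$ nodes. There is no product formula for a node
polynomial, and nodes with any distribution may lie on a hypersurface of degree
$r$, so that interpolation fails altogether.

We show that the classical theory nevertheless holds for typical nodes. Let
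$x_1,x_2,\ldots$ be independent points whose law $\mu$ has compact support
$K\subset\CC^n$ and satisfies the condition (\ref{eq:moderate}) below. Any
$L^p$ density, $p>1$, on $\RR^n$ or $\CC^n$ will do. Let $U$ be the
plurisubharmonic solution of logarithmic growth of
\begin{equation}\label{eq:MA}
 (dd^cU)^n=\mu ,
\end{equation}
and interpolate from $\cP_r$ at the first $N_r$ points. The main results are these:
\begin{itemize}
\item \textbf{Node polynomials.} Almost surely, every polynomial in $\cP_r$
that vanishes at all but $o(N_r)$ of the nodes is, up to a constant factor, of
size $e^{rU+o(r)}$, in the sense of $L^1$ convergence of logarithms
(Theorem~\ref{thm:node}).
\item \textbf{Basis functions.} The nodal basis function of $x_j$ has size
$e^{r(U-U(x_j))+o(r)}$, simultaneously for all $j$. The Lebesgue constant on $K$
satisfies
\[
 \Lambda_r^{1/r}\to\exp\bigl(\max_KU-\min_KU\bigr)\quad\text{in probability},
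\]
and the limit is $1$ exactly when $\mu$ is the equilibrium measure of $K$
(Theorems~\ref{thm:basis} and~\ref{thm:leb}).
\item \textbf{Region of convergence.} The interpolants of $f$ converge in
probability in the largest set $\{U<c\}$ to which $f$ extends holomorphically.
They are almost surely unbounded at every point of $\{U>c\}$ outside a
pluripolar set (Theorem~\ref{thm:runge}).
\end{itemize}

Most stability results in several variables concern structured nodes. Floater and
Gillette \cite{FG} built nodal bases for the serendipity elements of \cite{AA}
from lower sets in a Cartesian grid, and left open how the placement of the nodes
affects their quality. For lower sets in Leja grids there are algebraic bounds on
the Lebesgue constant; see \cite{HH}. The search for a several-variable form of
the classical theory goes back to Bloom, Bos, Christensen and Levenberg
\cite{BBCL1} and is surveyed in \cite{BBCL2}. Its main success is the theorem of
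Berman, Boucksom and Witt Nystr\"om \cite{BBW} that nodes with a nearly maximal
Vandermonde determinant follow the equilibrium measure. This gives a necessary
condition for $\Lambda_r^{1/r}\to1$, but no sufficient one.

Random nodes are almost surely unisolvent \cite{DSV}, and exponential growth of
$\Lambda_r$ for uniform samples has been observed numerically \cite{BKSV}. The
standard stability theory for independent samples uses least squares with
$N_r\log N_r$ points \cite{CM}. In K\"ahler geometry, Berman \cite{B1,B2} proved a
large deviation principle for points that repel each other through a positive
power of the Vandermonde determinant. For independent points he conjectured that
the logarithm of the determinant, averaged over all points but one and
normalized, converges to the solution of the Calabi--Yau equation. We know of no
earlier proof of this for $n\ge2$. It follows from Theorem~\ref{thm:node}, which
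we prove on any polarized manifold.

The argument has three steps. First, a sub-mean value inequality shows that
independent nodes have nearly maximal weighted determinant. Second, we add a
small cluster of nodes in an arbitrary ball and test the enlarged set on the
multiples of a node polynomial. This forces the node polynomial to be as large
on that ball, relative to $e^{rU}$, as it is anywhere. Third, we pass from most
basis functions to all of them by showing that every small subset of the nodes is
well separated. The last section applies the results to convergence and to
serendipity elements.

\section{Nodes and potentials}\label{sec:pot}

Let $X$ be a connected compact complex manifold of dimension $n$, and let $L$ be a
holomorphic line bundle on $X$ with a smooth Hermitian metric whose curvature form
$\omega$ is positive. Let $H_r$ be the space of holomorphic sections of $L^r$.
Its dimension $N=N_r$ is asymptotic to a positive multiple of $r^n$. Until
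Section~\ref{sec:conv}, $|s|$ denotes the pointwise norm of a section. We fix a
unit vector of $L$ over each node, so that the values of sections at nodes are
numbers. Polynomials correspond to $X=\mathbb{P}^n$, where $H_r=\cP_r$ and the
norm of $p$ at $z\in\CC^n$ is its modulus divided by $(1+|z|^2)^{r/2}$.

We refer to \cite{GZ} for the following facts. A function $u$ is
\emph{$\omega$-psh} if it is locally the sum of a plurisubharmonic and a smooth
function and $\omega+dd^cu\ge0$. We normalize $dd^c$ so that $r^{-1}\log|s|$ is
$\omega$-psh for $0\ne s\in H_r$. The set
\[
 \cU:=\{u\ \text{$\omega$-psh}:\ \max_Xu=0\}
\]
is compact in $L^1=L^1(X,dV)$, where $dV=\omega^n/\int\omega^n$, and it contains
\[
 u_s:=\frac1r\log\frac{|s|}{\max_X|s|}.
\]
If $\omega$-psh functions $u_j$ tend to an $\omega$-psh function $u$ in $L^1$, then
$\limsup u_j\le u$, with equality outside a pluripolar set. Moreover, by Hartogs'
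lemma,
\begin{equation}\label{eq:hartogs}
 \limsup_j\,\max_B(u_j-h)\le\max_B(u-h)
\end{equation}
for compact $B$ and continuous $h$. In particular $\max_X(u_j-u)\to0$ if $u$ is
continuous. For bounded $u$ we write $\MA(u)=(\omega+dd^cu)^n/\int\omega^n$.

A probability measure $\mu$ on $X$ is \emph{moderate} if there are $\alpha,A>0$
such that
\begin{equation}\label{eq:moderate}
 \int e^{-\alpha u}\,d\mu\le A,\qquad u\in\cU .
\end{equation}
Such a measure does not charge pluripolar sets. Monge--Amp\`ere measures of
H\"older continuous functions are moderate \cite{DNS}. Examples are $dV$ and the
equilibrium measure of a real cube, which is the product Chebyshev measure. By
H\"older's inequality, the class is closed under multiplication by $L^p$
densities, $p>1$. It therefore contains the measures named in the introduction.

Given a basis $s_1,\ldots,s_N$ of $H_r$ and a continuous $\varphi\in\cU$, define on
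$X^N$
\[
 G_r(x):=\frac1r\log\bigl|\det(s_i(x_j))\bigr|,\qquad
 F_r(x):=G_r(x)-\sum_{j=1}^N\varphi(x_j).
\]
The next theorem collects the known results that we use.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item[(a)] If $\mu$ is moderate, there is a unique bounded $\varphi\in\cU$ with
$\MA(\varphi)=\mu$, and it is continuous. We call it the \emph{potential} of $\mu$.
\item[(b)] Given $\eps,\alpha,A>0$ there is $\delta>0$ with the following
property. If $\varphi,\psi$ are potentials of measures satisfying
(\ref{eq:moderate}), and $\MA(\varphi)\{\psi>\varphi+\eps\}\le\delta$, then
$\psi\le\varphi+3\eps$ on $X$.
\item[(c)] If $\varphi\in\cU$ is continuous and $a\in X^N$ maximizes $F_r$, then
$N^{-1}\sum_j\delta_{a_j}\to\MA(\varphi)$ weakly as $r\to\infty$.
\item[(d)] For all large $r$ and every $x\in X$ there is $g\in H_r$ with $|g(x)|=1$
and $|g|\le2$. If $\varphi\in\cU$ is continuous and $\eps>0$, the second condition
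can be replaced by $|g|\le e^{r(\varphi-\varphi(x)+\eps)}$.
\end{enumerate}
\end{theorem}

Parts (a) and (b) are Ko{\l}odziej's existence and stability theory \cite{Ko}; see
\cite[Sections 2--3]{EGZ} and \cite{GZ}. It applies because (\ref{eq:moderate})
gives $\mu\le C\operatorname{cap}^2$ for the Monge--Amp\`ere capacity. Part (b) is
the result of iterating this bound together with the inequality
\[
 t^n\operatorname{cap}\{\psi>\varphi+s+t(1+\|\psi\|_\infty)\}
 \le\MA(\varphi)\{\psi>\varphi+s\},\qquad 0<t\le1 .
\]
Part (c) is \cite[Theorem A]{BBW}. In (d), $g$ is a normalized Bergman kernel
\cite{Ze}. For the second statement one first approximates $\varphi$ uniformly by a
smooth, strictly $\omega$-psh function.

We also need two standard consequences.

\begin{lemma}\label{lem:cont}
Let $\mu$ and $\nu$ be moderate.
\begin{enumerate}
\item[(a)] If $u_j\to u$ in $\cU$, then $\int|u_j-u|\,d\mu\to0$.
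\item[(b)] As $\tau\to0$, the potential $\varphi_\tau$ of $(1-\tau)\mu+\tau\nu$ tends
uniformly to the potential $\varphi$ of $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The $u_j$ are bounded in $L^2(\mu)$. If $w$ is a weak limit of a subsequence,
then convex combinations of its tails converge to $w$ $\mu$-a.e. They also
converge to $u$ in $L^1$, so $w=u$ $\mu$-a.e. Hence $\int u_j\,d\mu\to\int u\,d\mu$.
Since $\limsup u_j\le u$ and $(u_j-u)^+\le-u$, we also have
$\int(u_j-u)^+d\mu\to0$.

(b) Any sequence $\varphi_{\tau_j}$ with $\tau_j\to0$ has a subsequence that
converges in $L^1$, and so in $L^1(\mu+\nu)$. By Theorem~\ref{thm:known}(b) this
subsequence is uniformly Cauchy. Its limit is a continuous solution of
$\MA=\mu$ in $\cU$, and therefore equals $\varphi$.
\end{proof}

From now on, $\mu$ is moderate with potential $\varphi$, and $x_1,x_2,\ldots$ are
independent with law $\mu$. The \emph{nodes} of degree $r$ are $x_1,\ldots,x_N$.
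They are almost surely unisolvent for $H_r$, because $\mu$ does not charge
hypersurfaces. We write
\[
 \|s\|_\varphi:=\max_X|s|e^{-r\varphi},\qquad s\in H_r .
\]

\section{Vandermonde determinants}\label{sec:det}

We first need a way to smooth $\omega$-psh functions. Take a smooth partition of
unity $\chi_i$ subordinate to finitely many charts. Let $\rho_\eta$ be a smooth
radial mollifier of small radius $\eta$, and put
\[
 u^\eta:=\sum_i\chi_i\,(u*\rho_\eta),
\]
where the $i$th convolution is taken in the $i$th chart. Thus $u^\eta(x)$ is the mean
of $u$ with respect to a probability density that depends smoothly on $x$.

\begin{lemma}\label{lem:smooth}
There are constants $C_\eta$ and $\theta_\eta$, with $\theta_\eta\to0$ as
$\eta\to0$, such that for every $\omega$-psh $u$,
\[
 u^\eta\ge u-\theta_\eta,\qquad \operatorname{Lip}(u^\eta)\le C_\eta,\qquad
 \int u^\eta d\mu\le\int u\,d\mu+\theta_\eta .
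\]
\end{lemma}

\begin{proof}
We may assume $u\in\cU$. The Lipschitz bound holds because $\cU$ is bounded in
$L^1$. Let $h_i$ be a local potential of $\omega$ in the $i$th chart, so that $u+h_i$
is plurisubharmonic. The function
\[
 \tilde u^\eta:=\sum_i\chi_i\bigl((u+h_i)*\rho_\eta-h_i\bigr)
\]
differs from $u^\eta$ by $O(\eta)$, uniformly in $u$, and it decreases to $u$ as
$\eta\downarrow0$. This gives the first inequality. By Lemma~\ref{lem:cont}(a), the
functions $u\mapsto\int(\tilde u^\eta-u)\,d\mu$ are continuous on the compact set
$\cU$. They decrease to $0$, and Dini's theorem gives the last inequality.
\end{proof}

\begin{theorem}\label{thm:det}
Almost surely, $F_r(x_1,\ldots,x_N)=\max F_r-o(N)$.
\end{theorem}

\begin{proof}
In each variable separately, $G_r$ is $\omega$-psh or identically $-\infty$. It is
integrable with respect to $\mu^N$, as we see by applying
$\int u\,d\mu\ge\max u-C$ to one variable at a time. Let $G_r^\eta$ be the result of
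smoothing in all $N$ variables, and let $a$ maximize $F_r$. Again working with one
variable at a time, Lemma~\ref{lem:smooth} gives
\begin{gather*}
 G_r^\eta(a)\ge G_r(a)-N\theta_\eta,\qquad
 \EE\,G_r^\eta(x)\le\EE\,G_r(x)+N\theta_\eta,\\
 |G_r^\eta(x)-G_r^\eta(a)|\le C_\eta\sum_j\operatorname{dist}(x_j,a_j).
\end{gather*}
The empirical measures of $a$ and $x$ both tend to $\mu$, by
Theorem~\ref{thm:known}(c) and the law of large numbers. Since $G_r^\eta$ is
symmetric, we may reorder $a$, depending on $x$, so that the last sum has
expectation $o(N)$. Therefore
\[
 \EE\,G_r(x)\ge G_r(a)-2N\theta_\eta-o(N).
\]
Also $N^{-1}\sum_j\varphi(a_j)\to\int\varphi\,d\mu$. Letting $\eta\to0$ we obtain
$\EE\,F_r(x)=\max F_r-o(N)$.

The martingale differences of $G_r(x)$ are conditional means of terms
$u(x_j)-\int u\,d\mu$ with $u\in\cU$. By (\ref{eq:moderate}) their fourth moments
are bounded. Burkholder's inequality gives
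$\EE|G_r-\EE\,G_r|^4\le CN^2$. Since $\sum_rN_r^{-2}<\infty$, it follows that
$G_r-\EE\,G_r=o(N)$ almost surely. The law of large numbers gives the same for
$\sum_j\varphi(x_j)$.
\end{proof}

A large determinant does not bound the smallest singular value, but it does
control all except a few of them.

\begin{lemma}\label{lem:subspace}
Suppose that the conclusion of Theorem~\ref{thm:det} holds, and let
$W_r\subset H_r$ be subspaces with $\dim W_r\ge cN$ for some $c>0$. Then there are
non-zero $s\in W_r$ such that
\[
 \|s\|_\varphi\le e^{o(r)}\max_{j\le N}|s(x_j)|e^{-r\varphi(x_j)} .
\]
\end{lemma}

\begin{proof}
Let $e_i$ be the Lagrange basis at a maximizer $a$ of $F_r$, scaled so that
$|e_i(a_i)|=e^{r\varphi(a_i)}$. By maximality, $\|e_i\|_\varphi=1$. The matrix
$M=(e_i(x_j)e^{-r\varphi(x_j)})_{j,i}$ has entries of modulus at most $1$, so its
singular values are at most $N$. Its determinant has modulus
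$e^{r(F_r(x)-F_r(a))}=e^{-o(rN)}$. Hence, for each $\eps>0$, only $o(N)$ singular
values are below $e^{-\eps r}$. For large $r$, the space $W_r$ therefore contains a
non-zero $s=\sum v_ie_i$ with $|Mv|_2\ge e^{-\eps r}|v|_2$. Then
\[
 \|s\|_\varphi\le|v|_1\le Ne^{\eps r}|Mv|_\infty .\qedhere
\]
\end{proof}

\section{Node polynomials}\label{sec:node}

We can now identify the shape of every section that vanishes at most of the nodes.

\begin{theorem}\label{thm:node}
Almost surely the following holds. If $0\ne s_r\in H_r$, for $r$ in some infinite
set, and $s_r$ vanishes at all but $o(N_r)$ of $x_1,\ldots,x_{N_r}$, then
\[
 u_{s_r}\to\varphi\quad\text{in $L^1$}.
\]
\end{theorem}

\begin{proof}
Take a countable family of closed coordinate balls whose interiors form a base for
the topology. Let $B$ be one of them, let $\nu$ be normalized volume on $B$, and let
$\tau\in(0,1/2)$ be rational. We build a second sequence $y_1,y_2,\ldots$ as follows.
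With probability $1-\tau$ the next term is the first unused $x_j$, and with
probability $\tau$ it is a fresh sample from $\nu$. The $y_i$ are independent with
law $(1-\tau)\mu+\tau\nu$, whose potential is $\varphi_\tau$. Almost surely, for all
$B$ and $\tau$, the sequence $y$ satisfies Theorem~\ref{thm:det}, and the proportion
of its terms taken from $x$ tends to $1-\tau$. We fix such an outcome.

By compactness it suffices to show that $u=\varphi$ whenever $u_{s_r}\to u$ along a
subsequence. Put $t=\tau/(2n)$ and $k=r+\lfloor tr\rfloor$. Since
$(1-\tau)(1+t)^n<1$, for large $r$ each of $y_1,\ldots,y_{N_k}$ either lies in $B$ or
is one of $x_1,\ldots,x_{N_r}$. Consider the space of products
\[
 s_rq\in H_k,\qquad q\in H_{k-r},
\]
where $q$ vanishes at the $o(N_r)$ nodes at which $s_r$ does not. Its dimension is at
least $N_{k-r}-o(N_r)$, which is a positive fraction of $N_k$. Its members vanish at
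all of $y_1,\ldots,y_{N_k}$ outside $B$. Lemma~\ref{lem:subspace}, applied to $y$ in
degree $k$, gives $q_r\ne0$ with
\[
 \max_X|s_rq_r|e^{-k\varphi_\tau}\le e^{o(r)}\max_B|s_rq_r|e^{-k\varphi_\tau}.
\]
Taking logarithms and using $u_{q_r}\le0$, we find that on $X$,
\[
 u_{s_r}+\frac{k-r}{r}\,u_{q_r}-\frac kr\,\varphi_\tau
 \le\max_B\Bigl(u_{s_r}-\frac kr\,\varphi_\tau\Bigr)+o(1).
\]
Now integrate over $X$. Since $\int u_{q_r}dV\ge-C$, with $C$ depending only on
$(X,\omega)$, (\ref{eq:hartogs}) gives
\[
 \int\bigl(u-(1+t)\varphi_\tau\bigr)\,dV-Ct\le\max_B\bigl(u-(1+t)\varphi_\tau\bigr).
\]
Letting $\tau\to0$ and using Lemma~\ref{lem:cont}(b), we obtain
\[
 \int(u-\varphi)\,dV\le\max_B\,(u-\varphi).
\]
The function $u-\varphi$ is upper semicontinuous. Shrinking $B$ to a point shows that
it is everywhere at least its mean. So it is constant almost everywhere, and
$u=\varphi$ because both functions belong to $\cU$.
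\end{proof}

In particular, the theorem applies to the section
$z\mapsto\det(s_i(x_j))|_{x_1=z}$, which vanishes at $x_2,\ldots,x_N$. Its zero
divisor, divided by $r$, converges almost surely to $\omega+dd^c\varphi$. Taking
expectations, we find constants $c_r$ such that
\[
 \int G_r(\,\cdot\,,x_2,\ldots,x_N)\,d\mu(x_2)\cdots d\mu(x_N)-c_r\to\varphi
 \quad\text{in $L^1$}.
\]
When $\mu$ is a volume form, this is Berman's formula for the solution of the
Calabi--Yau equation.

\section{Basis functions}\label{sec:basis}

Let $\ell_j\in H_r$ be the nodal basis, $\ell_j(x_i)=\delta_{ij}$.
Theorem~\ref{thm:node} gives the shape of $\ell_j$. Its size depends on how small
this shape happens to be at $x_j$. We will see that for most $j$ it is not too small,
and we treat the remaining indices separately. The division into two cases is
suggested by the work of Rudelson and Vershynin on random matrices \cite{RV}.

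In the next two lemmas, $\eps>0$ is fixed and $d=\lfloor\eps r/2\rfloor$. The
constants $C$, $C_1$ depend only on $X$, $L$ and $\mu$.

\begin{lemma}\label{lem:rank}
There is a constant $C$ such that, with $b(m):=C(mN)^{1/(2n)}$ and $\delta>0$ small
enough, the following holds with probability tending to $1$. For every
$T\subset\{1,\ldots,N\}$ with $1\le m=\#T\le\delta N$, there is a subspace
$Y_T\subset\CC^T$ of dimension greater than $3m/4$, each element $y$ of which has the
form
\[
 y=(p(x_i))_{i\in T},\qquad p\in H_d,\quad\max|p|\le e^{b(m)}|y|_2 .
\]
\end{lemma}

\begin{proof}
Choose $k=O(m^{1/n})$ with $N_k>m$. For small $\delta$ and large $r$ we have
$k\le d/2$. For $i\in T$ choose $p_i\in H_k$ with $\max|p_i|=1$ that vanishes at the
earlier nodes of $T$ and depends measurably on those nodes only. Put
$a=C_1(mN)^{1/(2n)}$, and call $i$ \emph{bad} if $|p_i(x_i)|<e^{-a}$. By
(\ref{eq:moderate}), the conditional probability of this, given the earlier nodes, is
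at most
\[
 Ae^{-\alpha a/k}\le\Bigl(\frac m{eN}\Bigr)^{24},
\]
provided that $C_1$ is large enough. The probability that some $T$ has at least
$\#T/8$ bad indices is therefore at most
\[
 \sum_{m=1}^N\Bigl(\frac{eN}m\Bigr)^m2^m\Bigl(\frac m{eN}\Bigr)^{3m}
 \le\sum_{m=1}^N\Bigl(\frac m{eN}\Bigr)^m\to0 .
\]

Suppose that this does not happen, and let $T_0\subset T$ be the set of indices that
are not bad. By Theorem~\ref{thm:known}(d) there are $g_i\in H_{d-k}$ with
$|g_i|\le1$ and $|g_i(x_i)|\ge1/2$. The matrix $((p_ig_i)(x_l))_{l,i\in T_0}$ is
triangular, of order greater than $7m/8$. Its determinant has modulus at least
$(e^{-a}/2)^m$, and its singular values are at most $m$. Hence fewer than $m/8$ of
them are below $e^{-9(a+\log2m)}$, and more than $3m/4$ are at least this large.
Adding the rows $l\in T\setminus T_0$ does not decrease the singular values. Let $Y_T$
be the span of the corresponding left singular vectors of the enlarged matrix.
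\end{proof}

\begin{lemma}\label{lem:sparse}
For $\delta>0$ small enough, the following holds with probability tending to $1$.
Whenever $j\in S\subset\{1,\ldots,N\}$ and $\#S\le\delta N$, there is $p\in H_{2d}$
with
\[
 p(x_j)=1,\qquad p(x_i)=0\quad(i\in S\setminus\{j\}),\qquad\max|p|\le e^{\eps r}.
\]
\end{lemma}

\begin{proof}
Assume the conclusion of Lemma~\ref{lem:rank}, and suppose that there is no such $p$.
By the Hahn--Banach theorem there are numbers $c_i$, with $\max|c_i|=1$, such that
\begin{equation}\label{eq:relation}
 \Bigl|\sum_{i\in S}c_ih(x_i)\Bigr|\le e^{-\eps r}\max|h|,\qquad h\in H_{2d}.
\end{equation}
Starting from $\theta_0=1$, define
\[
 S_k=\{i\in S:|c_i|\ge\theta_k\},\qquad m_k=\#S_k,\qquad
 \theta_{k+1}=\frac{\theta_k\,e^{-2b(2m_k)}}{2N}.
\]
Let $k$ be the first index with $m_{k+1}\le\frac32m_k$, and put $T=S_{k+1}$,
$m=m_{k+1}$.

The vectors in $Y_T$ that are supported in $S_k$ form a space of dimension greater
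than $3m/4-m/3>m/4$. The conjugate-linear map $y\mapsto(\overline{c_iy_i})_{i\in T}$
is injective, and $Y_T$ has codimension less than $m/4$. Hence there are unit vectors
$y,y'\in Y_T$ such that $y$ is supported in $S_k$ and $y'$ is a positive multiple of
$(\overline{c_iy_i})$. They satisfy $\sum_{i\in T}c_iy_iy_i'\ge\theta_k$.

Let $h$ be the product of the two sections that represent $y$ and $y'$. Then
$\max|h|\le e^{2b(2m_k)}$, so the indices in $S\setminus T$ contribute at most
$\theta_k/2$ to the sum in (\ref{eq:relation}). It follows that
$\theta_k/2\le e^{-\eps r}e^{2b(2m_k)}$, and thus $\theta_{k+1}\le e^{-\eps r}$. On the
other hand, $m_0,\ldots,m_k$ increase geometrically and $m_k\le\delta N$, so
\[
 \log\frac1{\theta_{k+1}}\le C\sum_{l\le k}(m_lN)^{1/(2n)}
 \le C\delta^{1/(2n)}N^{1/n}\le C\delta^{1/(2n)}r .
\]
This is a contradiction if $\delta$ is small.
\end{proof}

\begin{theorem}\label{thm:basis}
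For every $\eps>0$, with probability tending to $1$,
\begin{equation}\label{eq:basis}
 |\ell_j(z)|\le e^{r(\varphi(z)-\varphi(x_j)+\eps)},\qquad z\in X,\quad j=1,\ldots,N .
\end{equation}
Moreover, $\max_j\|r^{-1}\log|\ell_j|-\varphi+\varphi(x_j)\|_{L^1}\to0$ in probability.
\end{theorem}

\begin{proof}
Let $\lambda_j=\|\ell_j\|_\varphi\,e^{r\varphi(x_j)}\ge1$. Then
\begin{equation}\label{eq:lambda}
 r^{-1}\log\lambda_j=\max_X(u_{\ell_j}-\varphi)-(u_{\ell_j}-\varphi)(x_j).
\end{equation}
Theorem~\ref{thm:node} applies to every choice of $j=j(r)$. So, almost surely,
$u_{\ell_j}\to\varphi$ in $L^1$ uniformly in $j$, and the first term on the right of
(\ref{eq:lambda}) tends to $0$ uniformly in $j$. The function $u_{\ell_1}$ depends only
on $x_2,\ldots,x_N$, and by Lemma~\ref{lem:cont}(a) it tends to $\varphi$ in
$L^1(\mu)$. Since $x_1$ is independent of it, $r^{-1}\log\lambda_1\to0$ in
probability. By symmetry, the set
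\[
 S=\{j:\lambda_j>e^{\eps r}\}
\]
has expected size $o(N)$. Hence, with probability tending to $1$, we have
$\#S\le\delta N$ and the conclusion of Lemma~\ref{lem:sparse} holds.

Let $j\in S$. Multiply the section $p$ of Lemma~\ref{lem:sparse} by a section of degree
$r-2d$ from Theorem~\ref{thm:known}(d). This gives $s\in H_r$ that equals $1$ at $x_j$,
vanishes at the other nodes of $S$, and satisfies
\[
 |s|\le e^{r(\varphi-\varphi(x_j)+C_0\eps)},\qquad C_0=2+\|\varphi\|_\infty .
\]
Comparing values at the nodes, we see that
\[
 \ell_j=s-\sum_{i\notin S}s(x_i)\,\ell_i .
\]
Therefore $\lambda_j\le(N+1)e^{(C_0+1)\eps r}$. As $\eps$ is arbitrary, this proves
(\ref{eq:basis}). The last claim follows from the identity
\[
 r^{-1}\log|\ell_j|-\varphi+\varphi(x_j)
 =(u_{\ell_j}-\varphi)-\max_X(u_{\ell_j}-\varphi)+r^{-1}\log\lambda_j .\qedhere
\]
\end{proof}

\section{Region of convergence}\label{sec:conv}

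We return to polynomials, and $|\cdot|$ is again the ordinary modulus. Let $\mu$ be
moderate, with compact support $K\subset\CC^n$. The function
\[
 U(z):=\varphi(z)+\tfrac12\log(1+|z|^2)
\]
is continuous and plurisubharmonic, differs from $\log(1+|z|)$ by a bounded function,
and solves (\ref{eq:MA}). In these terms (\ref{eq:basis}) reads
\begin{equation}\label{eq:basisU}
 |\ell_j(z)|\le e^{r(U(z)-U(x_j)+\eps)},\qquad z\in\CC^n .
\end{equation}
Let $I_rf=\sum_jf(x_j)\ell_j$ and $\Lambda_r=\max_K\sum_j|\ell_j|$. Recall that the
extremal function $V_K$ is the supremum of the plurisubharmonic functions of
logarithmic growth that are at most $0$ on $K$. The equilibrium measure is
$\mu_K=(dd^cV_K^*)^n$, where $*$ denotes upper regularization.

\begin{theorem}\label{thm:leb}
In probability,
\[
 r^{-1}\log\Lambda_r\to\max_KU-\min_KU .
\]
The limit is $0$ if and only if $\mu=\mu_K$.
\end{theorem}

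\begin{proof}
The upper bound follows from (\ref{eq:basisU}). For the lower bound, given $\eps>0$,
there is almost surely a $j$ with $U(x_j)<\min_KU+\eps$. By Theorem~\ref{thm:node} and
Lemma~\ref{lem:cont}(a), there are constants $c_r$ such that
\[
 r^{-1}\log|\ell_j|-c_r\to U\quad\text{in $L^1(\mu)$ and in $L^1_{\rm loc}(\CC^n)$}.
\]
Since $\ell_j(x_j)=1$, (\ref{eq:hartogs}) gives $c_r\ge-U(x_j)-o(1)$. Hence
\[
 \liminf_r\,r^{-1}\log\max_K|\ell_j|\ge\max_KU-\min_KU-\eps .
\]

If $U=c$ on $K$, the domination principle \cite{GZ} gives $U-c=V_K$, and so
$\mu=\mu_K$. Conversely, if $\mu=\mu_K$, then $U-V_K^*$ is constant by
Theorem~\ref{thm:known}(a). Since $V_K^*=0$ $\mu$-a.e.\ and $U$ is continuous, $U$ is
constant on $K$.
\end{proof}

Put $\Omega_c=\{U<c\}$. For $f\in C(K)$, let $\rho(f)$ be the supremum of those $c$ for
which $f$ agrees on $K\cap\Omega_c$ with a function holomorphic in $\Omega_c$. The
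following is the weighted Bernstein--Walsh estimate, with its usual proof.

\begin{lemma}\label{lem:approx}
Let $F$ be holomorphic in a neighborhood of $\{U\le c\}$ and let $\eps>0$. For large $r$
there is $p_r\in\cP_r$ such that
\[
 |F-p_r|\le e^{r(U-c+\eps)}\ \text{on $\{U\le c\}$},\qquad
 |p_r|\le e^{r(U-c+\eps)}\ \text{on $K\cap\{U\ge c\}$}.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth function with compact support in the domain of $F$, equal to $1$
near $\{U\le c\}$. By \cite[Theorem 4.4.2]{Ho} there is $h$ with
$\bar\partial h=F\bar\partial\chi$ and
\[
 \int|h|^2e^{-2rU}(1+|z|^2)^{-2}\le\int|F\bar\partial\chi|^2e^{-2rU}\le Ce^{-2rc}.
\]
The function $p_r=\chi F-h$ is entire, and this bound forces its degree to be at most
$r$. Apply the mean value inequality on balls of a small fixed radius, on which $U$
varies by less than $\eps/2$. We use it for $h$ near $\{U\le c\}$, where $h$ is
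holomorphic, and for $p_r$ on $K\cap\{U\ge c\}$.
\end{proof}

\begin{theorem}\label{thm:runge}
Let $f\in C(K)$.
\begin{enumerate}
\item[(a)] Let $c<\rho(f)$, and let $F$ be a holomorphic extension of $f$ to
$\Omega_{c'}$ for some $c'>c$. For every $\eps>0$, with probability tending to $1$,
\[
 |I_rf-F|\le e^{r(U-c+\eps)}\quad\text{on $\{U\le c\}$}.
\]
\item[(b)] Almost surely the following holds. If $p_r\in\cP_r$ agrees with $f$ at all but
$o(N_r)$ of $x_1,\ldots,x_{N_r}$, then outside a pluripolar set
\[
 \limsup_{r\to\infty}|p_r(z)|^{1/r}\ge e^{U(z)-\rho(f)} .
\]
In particular this holds for $p_r=I_rf$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Take $p_r$ from Lemma~\ref{lem:approx}. Since $f$ is bounded, for large $r$ we have
$|f-p_r|\le2e^{r(U-c+\eps)}$ on all of $K$. By (\ref{eq:basisU}),
\[
 |I_rf-p_r|\le\sum_j|(f-p_r)(x_j)|\,|\ell_j|\le2Ne^{r(U-c+2\eps)} .
\]
As $\eps$ is arbitrary, (a) follows.

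(b) We may assume $\rho(f)<\infty$. The differences $d_r=p_r-p_{r-1}$ vanish at all but
$o(N_r)$ nodes. Define $\rho'\in[-\infty,\infty]$ by
\[
 \beta_r=\sup_{\CC^n}|d_r|e^{-rU},\qquad\limsup_r\beta_r^{1/r}=e^{-\rho'} .
\]
The series $\sum d_r$ converges locally uniformly in $\Omega_{\rho'}$, so the $p_r$
converge there to a holomorphic function $F$. By the law of large numbers, every ball
centered on $K$ contains a positive fraction of the nodes. For large $r$ it therefore
contains a point of $K$ at which $p_r=f$. By continuity, $F=f$ on
$K\cap\Omega_{\rho'}$. Thus $\rho'\le\rho(f)$.

Choose a subsequence along which $\beta_r>0$ and $\beta_r^{1/r}\to e^{-\rho'}$. By
Theorem~\ref{thm:node} and (\ref{eq:hartogs}), along this subsequence
$r^{-1}\log(|d_r|/\beta_r)\to U$ in $L^1_{\rm loc}$. Hence
$\limsup|d_r|^{1/r}\ge e^{U-\rho'}$ outside a pluripolar set. The claim follows because
$|d_r|\le|p_r|+|p_{r-1}|$.
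\end{proof}

For $n=1$ and $\mu$ uniform on $[-1,1]$, we recover Runge's region and the rate
$\Lambda_r^{1/r}\to2$. For the uniform measure on the unit ball of $\CC^n$ we have, up to
a constant, $U=(|z|^2-1)/2$ in the ball and $U=\log|z|$ outside it. So
$\Lambda_r^{1/r}\to\sqrt e$ in every dimension. We end with two applications.

\subsection{Real case}

The following is the counterpart, for random nodes, of the theorem of Kalm\'ar and
Walsh.

\begin{corollary}\label{cor:real}
Let $K\subset\RR^n$. Then $\max_K|f-I_rf|\to0$ in probability for every $f$ that is
analytic near $K$ if and only if $\mu=\mu_K$.
\end{corollary}

\begin{proof}
If $\mu=\mu_K$, then $U=V_K+c_0$ for a constant $c_0$. A real compact set is polynomially
convex, so the sets $\Omega_c$ shrink to $K$ as $c\downarrow c_0$. Thus $\rho(f)>c_0$, and
Theorem~\ref{thm:runge}(a) gives geometric convergence.

Otherwise, choose $c$ with $\min_KU<c<\max_KU$. Take $w\in K$ and $\gamma>0$ such that
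the complex ball of radius $2\gamma$ about $w$ lies in $\Omega_c$. Consider the Runge
function
\[
 f(x)=\Bigl(\gamma^2+\sum_i(x_i-w_i)^2\Bigr)^{-1}.
\]
It has a pole in that ball, and $K$ meets the ball in a set that is not pluripolar. So
$\rho(f)\le c$.

Suppose that $I_rf\to f$ uniformly on $K$ in probability. For large $r$, the
configurations in $K^N$ whose interpolant is bounded on $K$ by $\max_K|f|+1$ then have
probability at least $1/2$. By the bounded differences inequality \cite{McD}, the sample
can be turned into such a configuration by changing at most $N^{3/4}$ nodes, except with
probability $O(e^{-\kappa\sqrt N})$ for some $\kappa>0$. Almost surely, therefore, there
are $p_r$ as in Theorem~\ref{thm:runge}(b) that are uniformly bounded on $K$. It follows
that $U\le c$ $\mu$-a.e., which is false.
\end{proof}

\subsection{Serendipity case}

Let $\cS_r$ be the serendipity space on $[-1,1]^n$. As nodes, take the vertices and, on
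each face of dimension $k\ge1$, as many independent points as the dimension of
$\cP_{r-2k}$ in $k$ variables. The counts on the faces are those of \cite{AA,FG}, so the
resulting elements are $C^0$ when neighboring cubes use the same nodes on common faces.

\begin{corollary}
If the points on each face are drawn from its product Chebyshev measure, then the nodes
are almost surely unisolvent for $\cS_r$, and their Lebesgue constant is $e^{o(r)}$ in
probability. If the interior points are drawn from the uniform measure instead, it almost
surely grows exponentially.
\end{corollary}

\begin{proof}
For a face $\sigma$ of dimension $k$, let $b_\sigma$ be the product of the factors
$1-x_i^2$ over its free variables and $(1\pm x_i)/2$ over its fixed variables, with signs
chosen so that the latter equal $1$ on $\sigma$. The space $\cS_r$ is the direct sum of
the spaces $b_\sigma\cP_{r-2k}(\sigma)$ \cite{AA}, and $b_\sigma$ vanishes on every other
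face of dimension at most $k$. We can therefore interpolate in order of increasing $k$.
On $\sigma$, we divide the current residual by $b_\sigma$ and interpolate it from
$\cP_{r-2k}(\sigma)$.

With probability tending to $1$, we have $b_\sigma\ge r^{-C}$ at all the nodes of $\sigma$,
for a constant $C$ depending on $n$. By Theorem~\ref{thm:leb}, each of the $n$ stages then
multiplies the bound by $e^{o(r)}$.

The basis function of an interior node is $b\,\ell_j/b(x_j)$, where $b=\prod_i(1-x_i^2)$ and
$\ell_j$ has degree $r-2n$. For the uniform measure, $U$ is not constant on the cube. The
convergence in $L^1(\mu)$ used in the proof of Theorem~\ref{thm:leb} shows that one of
these functions is exponentially large.
\end{proof}

Our estimates are exact on the exponential scale but give no rate for the term $o(r)$, and
the upper bounds hold in probability only. It would be interesting to know whether they
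hold almost surely, and how fast $\Lambda_r$ really grows for equilibrium samples when
$n\ge2$.

\begin{thebibliography}{99}

\bibitem{AA} D.~N. Arnold and G. Awanou, The serendipity family of finite elements,
Found. Comput. Math. 11 (2011), 337--344.

\bibitem{B1} R.~J. Berman, Large deviations for Gibbs measures with singular Hamiltonians
and emergence of K\"ahler--Einstein metrics, Comm. Math. Phys. 354 (2017), 1133--1172.

\bibitem{B2} R.~J. Berman, K\"ahler--Einstein metrics, canonical random point processes and
birational geometry, in: Algebraic Geometry: Salt Lake City 2015, Proc. Sympos. Pure Math.
97.1, Amer. Math. Soc., 2018.

\bibitem{BBW} R. Berman, S. Boucksom and D. Witt Nystr\"om, Fekete points and convergence
towards equilibrium measures on complex manifolds, Acta Math. 207 (2011), 1--27.

\bibitem{BKSV} L. Bia{\l}as-Cie\.z, D.~J. Kenne, A. Sommariva and M. Vianello, Evaluating
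Lebesgue constants by Chebyshev polynomial meshes on cube, simplex and ball,
arXiv:2311.18656.

\bibitem{BBCL1} T. Bloom, L. Bos, C. Christensen and N. Levenberg, Polynomial interpolation
of holomorphic functions in $\CC$ and $\CC^n$, Rocky Mountain J. Math. 22 (1992), 441--470.

\bibitem{BBCL2} T. Bloom, L. Bos, J.-P. Calvi and N. Levenberg, Polynomial interpolation and
approximation in $\CC^d$, Ann. Polon. Math. 106 (2012), 53--81.

\bibitem{CM} A. Cohen and G. Migliorati, Optimal weighted least-squares methods, SMAI J.
Comput. Math. 3 (2017), 181--203.

\bibitem{DSV} F. Dell'Accio, A. Sommariva and M. Vianello, Random sampling and unisolvent
interpolation by almost everywhere analytic functions, Appl. Math. Lett. 145 (2023), 108734.

\bibitem{DNS} T.-C. Dinh, V.-A. Nguy\^en and N. Sibony, Exponential estimates for
plurisubharmonic functions, J. Differential Geom. 84 (2010), 465--488.

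\bibitem{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, Singular K\"ahler--Einstein metrics,
J. Amer. Math. Soc. 22 (2009), 607--639.

\bibitem{FG} M.~S. Floater and A. Gillette, Nodal bases for the serendipity family of finite
elements, Found. Comput. Math. 17 (2017), 879--893.

\bibitem{GZ} V. Guedj and A. Zeriahi, Degenerate Complex Monge--Amp\`ere Equations, European
Math. Soc., 2017.

\bibitem{HH} P.-A. Hofmann and M. Hecht, Multivariate Lebesgue bounds for Leja-type lower
grids, arXiv:2610.40177.

\bibitem{Ho} L. H\"ormander, An Introduction to Complex Analysis in Several Variables, 3rd
ed., North-Holland, 1990.

\bibitem{Ko} S. Ko{\l}odziej, The complex Monge--Amp\`ere equation, Acta Math. 180 (1998),
69--117.

\bibitem{McD} C. McDiarmid, On the method of bounded differences, in: Surveys in
Combinatorics 1989, Cambridge Univ. Press, 148--188.

\bibitem{RV} M. Rudelson and R. Vershynin, The Littlewood--Offord problem and invertibility
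of random matrices, Adv. Math. 218 (2008), 600--633.

\bibitem{Walsh} J.~L. Walsh, Interpolation and Approximation by Rational Functions in the
Complex Domain, 5th ed., Amer. Math. Soc., 1969.

\bibitem{Ze} S. Zelditch, Szeg\H{o} kernels and a theorem of Tian, Internat. Math. Res.
Notices 1998, no.~6, 317--331.

\end{thebibliography}

\end{document}
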